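\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\type{type}
\newcommand\BC{{\mathbb C}}
\newcommand\BQ{{\mathbb Q}}
\newcommand\BZ{{\mathbb Z}}
\newcommand\Qbar{{\overline{\mathbb Q}}}
\newcommand\Zbar{{\overline{\mathbb Z}}}
\newcommand\Fpbar{{\overline{\mathbb F}_p}}
\newcommand\bC{{\mathbf C}}
\newcommand\bG{{\mathbf G}}
\newcommand\bH{{\mathbf H}}
\newcommand\bL{{\mathbf L}}
\newcommand\bM{{\mathbf M}}
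\newcommand\bN{{\mathbf N}}
\newcommand\bT{{\mathbf T}}
\newcommand\CG{{\mathcal G}}
\newcommand\CI{{\mathcal I}}
\newcommand\CN{{\mathcal N}}
\newcommand\CO{{\mathcal O}}
\newcommand\CP{{\mathcal P}}
\newcommand\CT{{\mathcal T}}
\newcommand\CU{{\mathcal U}}
\newcommand\CW{{\mathcal W}}
\newcommand\CX{{\mathcal X}}
\newcommand\CY{{\mathcal Y}}
\newcommand\fk{{\mathfrak k}}
\newcommand\fp{{\mathfrak p}}
\newcommand\cc{{\mathsf c}}
\newcommand\GF{{\bG^F}}
\newcommand\inv{^{-1}}
\newcommand\sR{{}^*\!R}
\newcommand\wt{\widetilde}
\newcommand\ol{\overline}
\newcommand\scal[2]{\langle #1,#2\rangle}

\begin{document}

\title[Ennola Duality for Characters of Reductive Groups]
{On Ennola Duality and the Character Values of Finite Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ennola duality for the whole character table of an arbitrary finite
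reductive group, in sufficiently large characteristic and with no hypothesis
on the centre. Expansion in generalised Green functions turns each entry of
the table of $G(q)$ into a polynomial in $\sqrt q$. We show that the same
polynomials, evaluated at $\sqrt{-r}$ for the primes $r$ in a set of positive
density, are up to sign the values of irreducible characters of the Ennola
dual group $G(-r)$. The matching of conjugacy classes comes from the compact
real form, and the matching of characters commutes with Lusztig induction.
The proof combines Brauer's characterisation of characters, generalised
Gelfand-Graev characters, and an action of $\SO(3)$ on the nilpotent cone
which is described in an appendix. The relation between almost characters and
character sheaves is not used.
\end{abstract}

\maketitle

\section{Introduction}
Let $\bG$ be a connected reductive group, and let $G(q)$ denote the finite
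groups which arise from a fixed rational form of $\bG$ as $q$ runs over the
powers of primes $p$. We suppose throughout that $p$ exceeds a bound $p_0$
which depends only on the root datum and its twist; the centre of $\bG$ is
arbitrary. Composing the Frobenius map with a Chevalley involution gives a
second family of groups, written $G(-q)$. Thus $\GL_n(-q)$ is the unitary
group, $E_6(-q)$ is ${}^2E_6(q)$, and $G(-q)\simeq G(q)$ if the Weyl group
contains $-1$. {\em Ennola duality} is the expectation that the character
table of $G(-q)$ results, up to the signs of its rows, from that of $G(q)$ by
the substitution $q\mapsto-q$. We prove this for every $\bG$, every
irreducible character and every conjugacy class.

For $\GL_n$ the duality was conjectured by Ennola \cite{En}. It was proved for
large $p$ by Hotta and Springer \cite{HS}, and in general by Kawanaka
\cite{Ka}, by means of his generalised Gelfand-Graev characters. For other
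groups it is known for certain parts of the table, namely the Green functions
\cite{Sh1,BS,Ka}, and the degrees and Lusztig induction of unipotent
characters \cite[\S3]{BMM}. It may also be observed in the tables of small
rank which have been computed. These results rest on explicit calculation. To
treat the whole table in the same way, one would need Lusztig's conjecture
relating almost characters to character sheaves (see \cite{Sh2,Bo,Wa}),
together with the roots of unity which occur in it and their dependence on
$q$. Our point of departure is the paper \cite{DLM2} of Digne, Lehrer and
Michel, where Gelfand-Graev characters are used to find those roots of unity
which affect the unipotent characters of exceptional groups at unipotent
classes. We use their formulae for unipotently supported functions, but shall
need neither the conjecture nor the roots of unity.

Since a character table is a matrix of numbers, the substitution has to be
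given a meaning. Let $\chi$ be an irreducible character of $G(q)$ and let $s$
be semisimple. On the unipotent elements $u$ of $C^\circ_\bG(s)$ we may write
$\chi(su)=\sum_\iota n_\iota\wt\CX_\iota(u)$, where the $\wt\CX_\iota$ are the
normalised characteristic functions of intersection cohomology complexes. The
values of the $\wt\CX_\iota$ are polynomials in $\sqrt q$. We treat the
$n_\iota$ as constants; for $\GL_n$ they are the combinations of roots of
unity which appear in Green's formulae \cite{Gr}. Each entry of the table thus
becomes a polynomial $X_{\chi,g}(v)$, with $\chi(g)=X_{\chi,g}(\sqrt q)$.

Our main result, Theorem \ref{thm:main}, contains the following statement.
There is a Galois number field $E$, depending on $q$, with this property. Let
$t=\pm r$, where $r$ is a power of a large prime, and suppose that the
Frobenius element of $r$ in $\Gal(E/\BQ)$, multiplied by complex conjugation
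if $t<0$, is that of $q$. Then there are injective maps $g\mapsto g_t$ and
$\chi\mapsto\chi_t$ from the classes and irreducible characters of $G(q)$ to
those of $G(t)$ such that
\begin{equation}\label{eq:intro}
\chi_t(g_t)=\pm X_{\chi,g}(\sqrt t),
\end{equation}
the sign being independent of $g$. For either sign of $t$, the admissible
primes $r$ have positive density. Taking $t<0$ and reading \eqref{eq:intro}
from left to right, we obtain the entire table of $G(q)$ by putting $r=-q$ in
the formulae for the characters of $G(-r)$. The roles of the two families may
be exchanged.

The paper is arranged as follows. In \S\ref{s:green} we collect what is needed
about a single finite group. In \S\ref{s:classes} we describe the classes of
$G(t)$ in characteristic zero, in terms of an element $\gamma$ of
$\Gal(\Qbar/\BQ)$. The cases $t>0$ and $t<0$ then differ by the conjugation
$\cc$ which defines the compact real form. Since every finite subgroup is
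conjugate into that form, $\cc$ acts trivially on the relevant data (Lemma
\ref{lem:j}). This matches the classes of the two families, and also their
elementary subgroups at primes other than $p$ (Lemma \ref{lem:subgroups}).
Section \ref{s:uni} shows that the generalised Green functions satisfy Ennola
duality for this particular matching.

In \S\ref{s:generic} we prove that a limit of irreducible characters, taken as
$\gamma$ varies, has integral multiplicities. At a prime $\ell\ne p$ this
follows from Brauer's theorem, and at $p$ from \S\ref{s:uni} and the
Gelfand-Graev characters. Section \ref{s:values} shows that the limit has norm
one, and deduces the main theorem and its consequences. Appendix \ref{s:nahm}
derives from a theorem of Kronheimer \cite{Kr} the deformation of $\cc$ to the
identity on which \S\ref{s:uni} depends.

Several of these ideas have precedents. Brauer's theorem was used to construct
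characters of $\GL_n(q)$ by Green \cite{Gr}. Broto, M{\o}ller and Oliver
\cite{BMO} compared the $\ell$-fusion systems of groups such as $G(q)$ and
$G(-r)$, and Eteve \cite{Et} has shown that, for connected centre, the
category of unipotent representations modulo $\ell$ is locally constant in
$q\in\BZ_\ell^\times$. The rotational symmetry of Kronheimer's equations was
applied to real forms by Vergne \cite{Ve}. The results of these last three
papers are not used here.

\section{Generalised Green functions, Gelfand-Graev characters and Lusztig
restriction}\label{s:green}

We regard $\Qbar$ as a subfield of $\BC$ and embed it in $\Qbar_2$, which is
the field of coefficients of all our sheaves. A class function on a finite
group is {\em integral} if its inner products with the irreducible characters
lie in the ring $\Zbar$ of algebraic integers.

In this section $\bG$ is a connected reductive group over $\Fpbar$ with Weyl
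group $W$, and $F$ is the Frobenius map of an $\mathbb F_q$-structure. The
bound $p_0\ge 2|W|$ will be increased finitely often, always in terms of the
root datum and its twist alone. We put $\Lambda=\Zbar[1/p_0!]$. Lusztig
induction $R^\bG_\bM$ and restriction $\sR^\bG_\bM$ do not depend on the
choice of a parabolic subgroup \cite{BM}. For their standard properties we
refer to \cite[Ch.~11--13]{DM}.

\subsection{Unipotently supported functions}\label{ss:unisupp}
Let $\bH$ be the connected centraliser of a rational semisimple element in an
$F$-stable Levi subgroup of $\bG$. The notation is that of \cite{DLM1} and
\cite[\S2]{DLM2}. A {\em pair} $\iota$ consists of a unipotent class $C_\iota$
of $\bH$ and an irreducible equivariant local system on it. For $u\in C_\iota$
put $A(u)=C_\bH(u)/C^\circ_\bH(u)$ and $a_\iota=|A(u)|$. The pairs fall into
blocks. A block $\CI$ is attached to a cuspidal pair $\iota_0$ of a Levi
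subgroup $\bL$ of $\bH$, and its members correspond to the irreducible
characters $\varphi_\iota$ of $W_\bH(\bL)$ \cite{ICC}. If $\iota$ is
$F$-stable, $\CY_\iota$ and $\CX_\iota$ are the characteristic functions of
the local system and of its intersection cohomology complex, and
$$\wt\CX_\iota=q^{c_\iota}\CX_\iota,\qquad
2c_\iota=\dim\bH-\dim C_\iota-\dim Z(\bL).$$
The $\wt\CX_\iota$ form a basis of the unipotently supported class functions
on $\bH^F$. We have $\CX_\iota=\sum_\kappa P_{\kappa,\iota}(q)\CY_\kappa$,
where the polynomials $P_{\kappa,\iota}$ have integer coefficients and are
produced by the algorithm of \cite[\S24]{CS}. Here $P_{\iota,\iota}=1$. For
$\kappa\neq\iota$, the polynomial $P_{\kappa,\iota}$ vanishes unless $\kappa$
is in the block of $\iota$ and
$C_\kappa\subset\ol{C_\iota}\setminus C_\iota$, and then its degree is less
than $c_\kappa-c_\iota$.

We need three formulae, valid for $p>p_0$. They are due to Lusztig
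\cite{CS,GF,US}, and appear in this form in \cite[\S\S3, 6]{DLM1} and
\cite[\S4.2]{DLM2}. Let $\bL_w$ be the twist of $\bL$ by $w\in W_\bH(\bL)$,
let $\wt\CX_{\iota_0,w}$ be the function on $\bL_w^F$ attached to the cuspidal
pair, which vanishes outside $C_{\iota_0}$, and let $\wt\varphi_\iota$ be the
(rational valued) preferred extension of $\varphi_\iota$. Distinct blocks are
orthogonal, and for $\iota,\kappa\in\CI^F$
\begin{align}
R^\bH_{\bL_w}(\wt\CX_{\iota_0,w})
&=\sum_{\iota\in\CI^F}\wt\varphi_\iota(wF)\wt\CX_\iota,\label{eq:ind}\\
\scal{\wt\CX_\iota}{\wt\CX_\kappa}
&=\frac1{|W_\bH(\bL)|}\sum_{w\in W_\bH(\bL)}
\frac{\wt\varphi_\iota(wF)\wt\varphi_\kappa(wF)}{|Z^\circ(\bL_w)^F|},
\label{eq:gram}\\
\scal{\Gamma_\iota}{\wt\CX_{\hat\kappa}}
&=\pm a_\iota\zeta_\CI\inv\,q^{c_\iota-c_\kappa}P_{\iota,\kappa}(q\inv).
\label{eq:ggg}
\end{align}
In the last formula $\kappa\mapsto\hat\kappa$ is an involution of $\CI^F$ and
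$\zeta_\CI$ is a root of unity. The function $\Gamma_\iota$ lies in the span
of the block, and is a combination of generalised Gelfand-Graev characters
whose coefficients are values of $\CY_\iota$; in particular it is integral.

If a class function $f$ equals $\sum n_\iota\wt\CX_\iota$ on the unipotent
elements, then \eqref{eq:ind} and \eqref{eq:gram} give
\begin{equation}\label{eq:coeff}
n_\iota=\frac1{|W_\bH(\bL)|}\sum_w\wt\varphi_\iota(wF)\,|Z^\circ(\bL_w)^F|\,
\scal{\sR^\bH_{\bL_w}f}{\wt\CX_{\iota_0,w}}.
\end{equation}

\begin{lemma}\label{lem:denom}
If $f$ is integral and $D$ is a common multiple of the $a_\iota$, then
$Dn_\iota\in\Zbar$ for all $\iota$.
\end{lemma}
\begin{proof}
The numbers $\scal{\Gamma_\iota}f$ lie in $\Zbar$, and the matrix
$(q^{c_\iota-c_\kappa}P_{\iota,\kappa}(q\inv))$ in \eqref{eq:ggg} is
unitriangular with integer entries.
\end{proof}

Choose $u\in C_\iota^F$ and regard $F$ as an automorphism of $A(u)$. By
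\cite[24.2]{CS} we have $\CY_\iota=\eta_\iota\CY^0_\iota$, where $\eta_\iota$
is a root of unity and $\CY^0_\iota$ is given by the values on $A(u)F$ of an
irreducible character of the finite group $A(u)\rtimes\langle F\rangle$. Only
finitely many such groups occur. We take $p_0$ so large that the $a_\iota$ and
the non-zero values of the $\CY_\iota^0$ are units of $\Lambda$.

\begin{lemma}\label{lem:polys}
There is a finite set $\mathcal R$ of polynomials over $\Qbar$, depending only
on the root datum of $\bG$ and its twist, such that each ratio
$\CX_\iota(u)/\CX_\iota(u')$, where $u'\in C_\iota^F$ and
$\CX_\iota(u')\neq0$, equals $R(q)$ for some $R\in\mathcal R$.
\end{lemma}
\begin{proof}
The algorithm has only finitely many possible inputs, so finitely many
$P_{\kappa,\iota}$ occur. The representations affording the $\CY^0_\iota$ are
all defined over one finite extension $\mathbb E$ of $\BQ_2$. The same is then
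true of the corresponding local systems with their Frobenius structures, so
$\eta_\iota\inv\CX_\iota$ takes values in $\mathbb E$. Hence if
$P_{\kappa,\iota}(q)\ne0$, then $\eta_\kappa/\eta_\iota$ is one of the
finitely many roots of unity in $\mathbb E$.
\end{proof}

We enlarge $\mathcal R$ so that it is stable under change of sign of the
variable, and take $p_0$ so large that distinct elements of $\mathcal R$ have
distinct values at every integer of absolute value greater than $p_0$.

\subsection{Types of elements}\label{ss:types}
For a class function $f$ on $\GF$ and a semisimple element $s$, let $f_s$ be
the unipotently supported function $u\mapsto f(su)$ on $C^\circ_\bG(s)^F$. The
character formula states that for $s\in\bM^F$
\begin{equation}\label{eq:charformula}
(\sR^\bG_\bM f)_s=\sR^{C^\circ_\bG(s)}_{C^\circ_\bM(s)}(f_s).
\end{equation}
In particular $\sR^\bG_\bM f(x)=f(x)$ if $x\in\bM^F$ and
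$C^\circ_\bG(x_s)\subset\bM$. Here and below $x=x_sx_u$ is the Jordan
decomposition.

Let $\Pi$ be a finite set of primes which contains the prime divisors of $|W|$
but not $p$, and let $\Pi'$ be the set of primes outside $\Pi\cup\{p\}$. We
call $x$ a {\em $\Pi$-element} if the order of $x_s$ is a $\Pi$-number. Each
$g\in\GF$ is uniquely a product $xz=zx$ of a $\Pi$-element $x$ and an element
$z$ of $\Pi'$-order. Let $\Irr_\Pi(\GF)$ be the union of the Lusztig series
whose semisimple label has $\Pi$-order. Its members are the constituents of
the $R^\bG_\bT(\theta)$ with $\theta$ of $\Pi$-order. Lusztig induction and
restriction preserve the spans of these sets.

\begin{lemma}\label{lem:types}
Let $g=xz$ be as above and put $\bM=C_\bG(z)$.
\begin{enumerate}
\item[(i)] $\bM$ is a Levi subgroup, and $z\in Z^\circ(\bM)$.
\item[(ii)] For $\chi\in\Irr_\Pi(\GF)$ we have $\chi(g)=\sR^\bG_\bM\chi(x)$.
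\item[(iii)] $|\Irr_\Pi(\GF)|$ is the number of classes of $\Pi$-elements of
$\GF$.
\end{enumerate}
\end{lemma}
We call the $\GF$-class of $(\bM,x)$ the {\em type} of $g$.
\begin{proof}
The group $\bM/\bM^\circ$ is a subquotient of $W$ whose exponent divides the
order of $z$, so it is trivial. Let $\Phi_z$ be the root system of $\bM$. The
index of connection of $\Phi_z$ divides $|W|$. Therefore any character of the
maximal torus which lies in $\BQ\Phi_z$ is trivial on $z$. This proves (i).
Statement (ii) follows from \eqref{eq:charformula}, since $z$ acts trivially
in each member of $\Irr_\Pi(\bM^F)$.

If a combination $f$ of members of $\Irr_\Pi(\GF)$ vanishes on the
$\Pi$-elements, then so does each $\sR^\bG_\bM f$ by \eqref{eq:charformula},
and $f=0$ by (ii). On the other hand, let $\chi$ be any irreducible character.
By (i) applied to the dual group, the $\Pi'$-part of its label has as
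centraliser a Levi subgroup, dual to a Levi subgroup $\bL$ of $\bG$. By
\cite[13.25, 13.30]{DM} we have $\chi=\pm R^\bG_\bL(\lambda\eta)$, with
$\lambda$ linear of $\Pi'$-order and $\eta\in\Irr_\Pi(\bL^F)$. Thus $\chi$
agrees with $\pm R^\bG_\bL(\eta)$ on $\Pi$-elements. So $\Irr_\Pi(\GF)$
restricts to a basis of the class functions on the set of $\Pi$-elements.
\end{proof}

\begin{lemma}\label{lem:uncert}
Let $\bM$ be an $F$-stable Levi subgroup, $x\in\bM^F$ and $Z=Z^\circ(\bM)^F$.
\begin{enumerate}
\item[(i)] For $\chi\in\Irr(\GF)$, the function
$z\mapsto\sR^\bG_\bM\chi(xz)$ is a linear combination of at most $|W|$ linear
characters of $Z$.
\item[(ii)] For $p_0$ large enough, a linear combination of at most $2|W|$
linear characters of $Z$ is zero if it vanishes at all $z$ such that
$C^\circ_\bG(x_sz)\subset\bM$.
\end{enumerate}
\end{lemma}
\begin{proof}
The constituents of $\sR^\bG_\bM\chi$ lie in at most $|W|$ geometric series of
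$\bM^F$, and the series determines the central character on $Z$. This is (i).

If $f\neq0$ is a combination of $k$ linear characters, then
$\max|f|^2\le k\scal ff$ by the Cauchy-Schwarz inequality, so the support of
$f$ has at least $|Z|/k$ elements. It therefore suffices to show that the
proportion of $z$ excluded in (ii) is $O(1/q)$. Each such $z$ satisfies
$\alpha(x_sz)=1$ for some root $\alpha$ of $\bG$, relative to a maximal torus
of $\bM$ containing $x_s$, whose restriction $\alpha'$ to $Z^\circ(\bM)$ is
non-trivial. The proportion of solutions is at most $1/e$, where $e$ is the
order of $\alpha'$ on $Z$. On the character lattice of $Z^\circ(\bM)$ write
$F=q\phi$, with $\phi$ of finite order. Then $e\alpha'=(q\phi-1)\lambda$ for
some $\lambda\ne0$ in the lattice, whence
$e\|\alpha'\|\ge(q-1)\|\lambda\|$ for a $\phi$-invariant norm. There are
finitely many possibilities for the lattice, $\phi$ and $\alpha'$, so
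$1/e=O(1/q)$.
\end{proof}

\section{Compact forms and rational conjugacy classes}\label{s:classes}

\subsection{The setup}\label{ss:setup}
From now on $\bG$ is a pinned split reductive group over $\BZ$, with maximal
torus $\bT$. Let $\omega$ be the Chevalley involution, which inverts $\bT$ and
sends $x_\alpha(a)$ to $x_{-\alpha}(-a)$ for each simple root $\alpha$. The
finite group $N=N_\bG(\bT)(\BZ)$ maps onto $W$ and is fixed pointwise by
$\omega$; we write $\dot w$ for an element of $N$ above $w$. Fix an
automorphism $\sigma$ of $\bG$ over $\BZ$, of finite order, which stabilises
$\bT$ and commutes with $\omega$. For a power $q$ of $p$, let $F_q$ be the
standard Frobenius map of $\bG(\Fpbar)$, and put
$$G(q)=\bG(\Fpbar)^{\sigma F_q},\qquad
G(-q)=\bG(\Fpbar)^{\omega\sigma F_q}.$$
Every group $\GF$ of \S\ref{s:green} is of the form $G(q)$, with $\sigma$
preserving the pinning.

Let $\CG=\Gal(\Qbar/\BQ)$, acting on $\bG(\Qbar)$, and let
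$\gamma_\infty\in\CG$ be complex conjugation. Put $\cc=\omega\gamma_\infty$.
This is an antiholomorphic involution of $\bG(\BC)$ whose group of fixed
points $K$ is a maximal compact subgroup. We write $\fk$ for its Lie algebra.

\begin{definition}
A {\em datum} $\tau$ consists of an integer $t=\pm q$, where $q$ is a power of
a prime $p>p_0$, a prime $\fp$ of $\Zbar$ above $p$, and an element
$\mathrm{Fr}\in\CG$ which stabilises $\fp$ and induces the $q$-th power map on
$\Zbar/\fp=\Fpbar$. We put
\begin{align*}
\gamma_\tau&=\mathrm{Fr},&\delta_\tau&=\sigma\gamma_\tau,&
v_\tau&=\sqrt q&&\text{if }t>0,\\
\gamma_\tau&=\gamma_\infty\mathrm{Fr},&\delta_\tau&=\cc\sigma\gamma_\tau,&
v_\tau&=i\sqrt q&&\text{if }t<0.
\end{align*}
\end{definition}

In both cases $v_\tau^2=t$, the map $\delta_\tau$ reduces modulo $\fp$ to the
Frobenius map $F$ which defines $G(t)$, and $\gamma_\tau(\zeta)=\zeta^t$ for
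each root of unity $\zeta$ of order prime to $p$. So if
$\gamma_{\tau_k}\to\gamma_\tau$, then $t_k\to t$ in $\BZ_\ell$ for any prime
$\ell$ which divides neither $t$ nor the $t_k$. By Chebotarev's theorem, each
non-empty open subset of $\CG$ contains elements $\gamma_\tau$ for which $t$
has a prescribed sign and $|t|$ is an arbitrarily large prime.

\subsection{Marked Levi subgroups}\label{ss:marked}
A {\em marked Levi subgroup} over an algebraically closed field is a pair
$\xi=(\bM,x)$, where $\bM$ is a Levi subgroup of $\bG$ and $x\in\bM$ has
semisimple part of finite order. These are the objects of a groupoid, whose
morphisms $\xi\to\xi'$ are the connected components of the transporter
$\{g\in\bG\mid g\xi g\inv=\xi'\}$. We denote a component by any of its
elements.

If $\delta$ is an automorphism of a groupoid, a {\em $\delta$-point} is a pair
$(\xi,h)$ with $h:\delta\xi\to\xi$. An isomorphism $(\xi,h)\to(\xi',h')$ is a
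morphism $g:\xi\to\xi'$ such that $gh=h'\delta(g)$. Over $\Fpbar$, Lang's
theorem identifies the isomorphism classes of $F$-points with the
$\GF$-classes of $F$-stable marked Levi subgroups: one sends $(\xi,h)$ to
$a\xi a\inv$, where $a\inv F(a)=h$. If $\bN$ is the stabiliser of
$a\xi a\inv$, the automorphism group of $(\xi,h)$ is $(\bN/\bN^\circ)^F$.

A {\em triple} in $\fk$ is an element $\rho=(\rho_1,\rho_2,\rho_3)$ of $\fk^3$
which satisfies $[\rho_2,\rho_3]=\rho_1$ and the cyclic permutations of this
relation. Then $e=\rho_2+i\rho_3$ is nilpotent, $(e,2i\rho_1,-\cc e)$ is an
$\mathfrak{sl}_2$-triple, and $\Ad(\exp\pi\rho_2)e=\cc e$. We say that a
marked Levi subgroup $(\bM,x)$ over $\BC$ is {\em adapted} if $K$ contains
$x_s$ and the maximal compact subgroup of $Z^\circ(\bM)$, and
$x_u=\exp(\rho_2+i\rho_3)$ for a triple $\rho$. In this case $x_s$ and
$Z^\circ(\bM)$ centralise $\rho$, since they fix both $e$ and $\cc e$.

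\begin{lemma}\label{lem:j}
There is a unique family of morphisms $j_\xi:\cc\xi\to\xi$, natural in $\xi$,
such that $j_\xi=\exp(-\pi\rho_2)$ when $\xi$ is adapted.
\end{lemma}
\begin{proof}
Given $(\bM,x)$, choose a homomorphism $\SL_2\to C^\circ_\bM(x_s)$ attached to
$x_u$ by the Jacobson-Morozov theorem. The image of $\SU(2)$, the element
$x_s$ and the maximal compact subgroup of $Z^\circ(\bM)$ commute with each
other, so they generate a compact group $D$. Conjugating $D$ into $K$, we see
that every $\xi$ is conjugate to an adapted one.

It remains to check naturality for a morphism $g:\xi\to\xi'$ between adapted
objects, with triples $\rho$ and $\rho'$. Two $\mathfrak{sl}_2$-triples of
$C^\circ_\bM(x_s)$ with the same first term are conjugate under the unipotent
radical of its centraliser. So we may move $g$ within its component to arrange
that $\Ad(g)\rho=\rho'$. Form $D$ using $\rho$; then both $D$ and $gDg\inv$
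lie in $K$. Write $g=k\exp(iY)$ with $k\in K$ and $Y\in\fk$. The element
$\cc(g)\inv g=\exp(2iY)$ centralises $D$, hence so does $Y$. Therefore $k$
lies in the component of $g$, and $\Ad(k)\rho=\rho'$. As $\cc(k)=k$, we get
$j_{\xi'}\cc(k)=kj_\xi$.
\end{proof}

Connected components are the same over $\Qbar$ as over $\BC$. Hence for each
$\gamma\in\CG$ we obtain an equivalence
\begin{equation}\label{eq:ennola}
(\xi,h)\longmapsto(\xi,h\,j_{\sigma\gamma\xi})
\end{equation}
from the $\sigma\gamma$-points to the $\cc\sigma\gamma$-points over $\Qbar$.
This is Ennola duality for classes.

\subsection{Reduction modulo $p$}\label{ss:reduction}
There are finitely many subgroups $\bH$ generated by $\bT$ and the root
subgroups of a closed subsystem. They are defined over $\BZ$ and are stable
under $\cc$. For each of them choose a finite set $\CU_\bH\subset\bH(\Qbar)$
of unipotent elements which meets every unipotent class, in such a way that
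the family $(\CU_\bH)$ is stable under $\CG$, $\sigma$, $\omega$ and $N$. Call
$\xi=(\bM,su)$ {\em standard} if $s\in\bT\subset\bM$ and $u\in\CU_\bH$, where
$\bH=C^\circ_\bM(s)$. Every marked Levi subgroup over $\Qbar$ is conjugate to
a standard one. A standard $\xi$ can be made adapted by an element of $\bH$,
so $j_\xi$ is the morphism $j_u$ which Lemma \ref{lem:j} attaches to the
unipotent element $u$ of the group $\bH$.

The transporter between standard objects $(\bM,su)$ and $(\bM',s'u')$ is the
disjoint union of the varieties
\begin{equation}\label{eq:transp}
\{g\in\dot w\bH\mid gug\inv=u'\},
\end{equation}
taken over the cosets $\dot w\bH$ such that $w(\bM,s)=(\bM',s')$. The same
holds in characteristic $p$. Only finitely many varieties \eqref{eq:transp}
occur, whatever the orders of $s$ and $s'$. By spreading out
\cite[\S6.1]{BBD}, we may therefore choose a Galois number field $E_0$, and
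increase $p_0$, so that the following are defined over $E_0$, extend over its
ring of integers with $p_0!$ inverted, and reduce to the corresponding objects
in each characteristic $p>p_0$:
\begin{itemize}
\item[(a)] the unipotent classes of each $\bH$, with their closures and
dimensions, the elements of $\CU_\bH$, and their orbit maps, which are smooth
and surjective onto the classes;
\item[(b)] the connected components of the varieties \eqref{eq:transp};
\item[(c)] the reductive quotients of the $C^\circ_\bH(u)$, which we take to
be split, their root data, and the isomorphisms between these induced by the
components in (b) and by $\sigma$, $\omega$ and $\CG$;
\item[(d)] the intersection cohomology complexes of the pairs of each $\bH$,
with their cohomology sheaves and their blocks, and the isomorphisms between
these complexes and their inverse images under $\CG$, $\sigma$, $\omega$ and
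$N$.
\end{itemize}
This is the last condition on $p_0$.

Let $\tau$ be a datum. Reduction modulo $\fp$ maps the elements of
$\bT(\Qbar)$ of finite order prime to $p$ bijectively onto $\bT(\Fpbar)$, and
does not change the set of roots which are trivial on them. By (a) and (b) it
is therefore an equivalence from the groupoid of standard objects with $s$ of
order prime to $p$ to the groupoid over $\Fpbar$, and it takes $\delta_\tau$
to $F$. Composing with \eqref{eq:ennola} when $t<0$, we get a bijection from
the isomorphism classes of $\sigma\gamma_\tau$-points with $x_s$ of order
prime to $p$ onto the $G(t)$-classes of $F$-stable marked Levi subgroups. We
call it {\em specialisation at $\tau$}.

We shall use four operations on a point $((\bM,x),h)$. We may replace $x$ by
$x_s$. We may multiply $x$ by a torsion element of $Z^\circ(\bM)$ fixed by
$\Ad(h)\sigma\gamma$. We may replace $\bM$ by a stable Levi subgroup
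$\bM'\supset\bM$ with $C^\circ_{\bM'}(x_s)=C^\circ_\bM(x_s)$. Finally, when
$\bM=\bG$ we may pass to the type of $x$, defined over $\Qbar$ as in
\S\ref{ss:types}. These operations preserve standard objects and are
compatible with $j$ and with reduction, so they commute with specialisation.

\begin{lemma}\label{lem:subgroups}
Let $\tau$ be a datum, $u\in G(t)$ a unipotent element, and $S$ a subgroup of
$C_{G(t)}(u)$ of order prime to $p$.
\begin{enumerate}
\item[(i)] There are a unipotent element $\tilde u\in\bG(\Qbar)$, a
homomorphism $y\mapsto\tilde y$ from $S$ to its centraliser, and an element
$h\in\bG(\Qbar)$ such that, for each $y\in S$, the pair
$((\bG,\tilde u\tilde y),h)$ is a $\sigma\gamma_\tau$-point which specialises
to the class of $uy$.
\item[(ii)] Let $\tau'$ be a datum such that $t'$ is a sufficiently large
positive prime and $\gamma_{\tau'}$ is sufficiently close to $\gamma_\tau$.
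Then there are a unipotent element $u'\in G(t')$ and a homomorphism
$y\mapsto y'$ from $S$ to $C_{G(t')}(u')$ such that the same pairs specialise
at $\tau'$ to the classes of the $u'y'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\CO$ be the localisation of $\Zbar$ at $\fp$, a henselian ring, and write
$\delta=\delta_\tau$. Recall that if $\bC$ is a smooth affine group over
$\CO$, then any homomorphism from a finite group of order prime to $p$ to
$\bC(\Fpbar)$ lifts to $\bC(\CO)$, and two lifts are conjugate by an element
which reduces to $1$ (see for example \cite[Appendix A]{DHKM}).

Write $u=a\bar u_0a\inv$, where $\bar u_0$ is the reduction of some
$\tilde u\in\CU_\bG$. By (a), the centraliser $\bC$ of $\tilde u$ is smooth
over $\CO$, and $a\inv F(a)$ lifts to an element $h_1\in\bG(\CO)$ which
conjugates $\delta\tilde u$ to $\tilde u$. Lift $y\mapsto a\inv ya$ to a
homomorphism $y\mapsto\tilde y$ into $\bC(\CO)$. Then
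$y\mapsto h_1\delta(\tilde y)h_1\inv$ is another lift. After multiplying $h_1$
by an element of $\bC(\CO)$ which reduces to $1$, we may thus suppose that
$\Ad(h_1)\delta$ fixes $\tilde u$ and each $\tilde y$.

We claim that $\tilde u\tilde y$ is conjugate under $\bG(\CO)$ to a standard
element. By the uniqueness of lifts, some element of $\bG(\CO)$ takes
$\tilde y$ to an element $s$ of $\bT$. It takes $\tilde u$ to an element $u_1$
of $\bH(\CO)$, where $\bH=C^\circ_\bG(s)$. The fixed points of $\tilde y$ in
$\bC$ form a smooth group, so the class of $u_1$ in $\bH$ has the same
dimension in both fibres. By (a), $u_1$ is then a section of a single class,
and is conjugate under $\bH(\CO)$ to an element of $\CU_\bH$. This proves the
claim. It follows that the class attached to the $\delta$-point
$((\bG,\tilde u\tilde y),h_1)$ may be found by reducing $\tilde u\tilde y$ and
$h_1$ directly, so it is the class of $uy$.

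If $t>0$ take $h=h_1$. Suppose that $t<0$. Apply the Jacobson-Morozov theorem
in the centraliser of the finite group $\sigma\gamma_\tau(\tilde S)$. As in
Lemma \ref{lem:j}, we find that one element of $\bG(\BC)$ makes all the
objects $\sigma\gamma_\tau(\bG,\tilde u\tilde y)$ adapted, with the same
triple. Their morphisms $j$ therefore have a common representative $j_0$,
which we may take in $\bG(\Qbar)$. Then $h=h_1j_0\inv$ satisfies (i).

For (ii), fix elements of $\bG(\Qbar)$ which conjugate the $\tilde u\tilde y$
to standard form. For $\tau'$ as stated, these elements, and also $\tilde u$,
$h$ and the $\tilde y$, are integral at $\fp'$, and $\gamma_{\tau'}$ acts on
them as $\gamma_\tau$ does. Reduce them modulo $\fp'$ and apply Lang's theorem
to the reduction of $h$.
\end{proof}

\subsection{Types in a neighbourhood of a datum}\label{ss:nbhd}
For the rest of the paper we fix a datum $\tau_0$, of either sign, and write
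$t_0$ and $\gamma_0$ for its integer and its element of $\CG$. Let $n$ be the
largest divisor of $|G(t_0)|$ prime to $t_0$. Fix a finite set $\Pi$ of primes
which contains the prime divisors of $n|W|$ but not that of $t_0$, and put
$m=n\prod_{\ell\in\Pi}\ell$. Let $\Omega$ be an open and closed neighbourhood
of $\gamma_0$ whose elements agree with $\gamma_0$ on $E_0$ and on the $m$-th
roots of unity. Let $\Sigma$ be the set of data $\tau$ such that
$\gamma_\tau\in\Omega$ and $p\notin\Pi$. It contains $\tau_0$.

The standard objects with $s^n=1$ form a finite groupoid, on which all
$\gamma\in\Omega$ act in the same way. Let $\CT$ be the set of isomorphism
classes of its $\sigma\gamma$-points. We have $|G(t)|=|O(t)|$ for a polynomial
$O$ with integer coefficients, and $t\equiv t_0\pmod m$ for $\tau\in\Sigma$.
So the $\Pi$-part of $|G(t)|$ is $n$. Specialisation therefore identifies
$\CT$, for each $\tau\in\Sigma$, with the set of $G(t)$-classes of $F$-stable
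pairs $(\bM,x)$ in which $x$ is a $\Pi$-element. In particular we have maps
$\type:G(t)\to\CT$. For $a=(\bM,x)\in\CT$ put
$$d_a=\dim C_\bM(x)-\dim Z(\bM).$$

\begin{lemma}\label{lem:mass}
For each $a\in\CT$ there are rational functions $m_a^+$ and $m_a^-$ such that,
for all $\tau\in\Sigma$, the proportion of the elements of $G(\pm q)$ which
have type $a$ is $m_a^\pm(q)$. There is a number $\mu_a>0$, the same for both
signs, such that $m_a^\pm(q)\sim\mu_aq^{-d_a}$ as $q\to\infty$.
\end{lemma}
\begin{proof}
Let $\bN$ be the stabiliser of $(\bM,x)$, so that $\bN^\circ=C_\bM^\circ(x)$.
The proportion is $z_\bM/|\bN^F|$, where $z_\bM$ is the number of elements of
$\Pi'$-order in $Z^\circ(\bM)^F$ whose centraliser is $\bM$. The order of
$(\bN/\bN^\circ)^F$ is that of the automorphism group of $a$, and is
independent of $\tau$. By (c), $|\bN^{\circ F}|$ is given for each sign by a
fixed monic polynomial in $q$ of degree $\dim\bN$.

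By Lemma \ref{lem:types}(i) and M\"obius inversion,
$z_\bM=\sum\mu(\bM,\bM')|Z^\circ(\bM')^F|_{\Pi'}$, summed over the $F$-stable
Levi subgroups $\bM'\supset\bM$. Represent $a$ by a standard point with
$h\in\dot w\bH$. For either sign, the $\bM'$ correspond to the
$w\sigma$-stable Levi subsystems containing that of $\bM$, and
$|Z^\circ(\bM')^F|=|\det(t\,w\sigma-1)|$, the determinant being taken on the
cocharacters of $Z^\circ(\bM')$. The $\Pi$-part of this order is constant on
$\Sigma$, by the choice of $m$. So for each sign $z_\bM$ is a polynomial in
$q$, with leading term $q^{\dim Z(\bM)}/|Z^\circ(\bM)^F|_\Pi$.
\end{proof}

In general $m^-_a(q)\ne m_a^+(-q)$. For instance, the number of classes of
$\GL_2(q)$ is $q^2-1$, while that of $\GL_2(-q)$ is $(q+1)^2$. Thus
orthogonality relations are not transported formally by the substitution.

\section{Ennola duality on the unipotent set}\label{s:uni}

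\begin{theorem}\label{thm:stalks}
Let $\bH$ be as in \S\ref{ss:reduction}, and let $A$ be the intersection
cohomology complex of a pair, on the unipotent variety of $\bH$ over $\Qbar$.
There is an isomorphism $\phi_\cc:\cc^*A\to A$ such that, for every unipotent
element $u$ and every $k$, the map
$\mathcal H^k_{\cc u}A\to\mathcal H^k_uA$ induced by $\phi_\cc$ is the action
of $j_u$.
\end{theorem}
\begin{proof}
By the comparison theorem \cite[6.1.2]{BBD} we may work over $\BC$ in the
classical topology, and by the exponential map on the nilpotent cone $\CN$ of
$\bH$. Let $r:[0,\pi]\times\CN\to\CN$ be the homotopy from the identity to
$\cc$ given by Theorem \ref{thm:rotation}. Each path
$\theta\mapsto r_\theta(e)$ stays in one orbit, so the cohomology sheaves of
$r^*A$ are locally constant on the fibres of the projection to $\CN$. Hence
$r^*A$ is an inverse image from $\CN$ \cite[2.7.8]{KS}. Restriction to the two
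ends gives an isomorphism $A\to\cc^*A$, which on stalks is parallel transport
along these paths. Let $\phi_\cc$ be its inverse.

If $e=\rho_2+i\rho_3$ for a triple $\rho$, the path is
$\theta\mapsto\Ad(\exp\theta\rho_2)e$. For an equivariant sheaf, transport
along it is the action of $\exp\pi\rho_2$. This proves the assertion when $u$
is adapted. Since $\bH$ is connected, the maps induced by $\phi_\cc$ on
cohomology sheaves are equivariant, and the general case follows from the
naturality of $j$.
\end{proof}

Let $b$ run over the elements of $\CT$ whose marked element is semisimple.
Represent each by a standard point $((\bM,s),\dot w)$, and put
$\bH=C^\circ_\bM(s)$. For $\gamma\in\Omega$, the map
$\vartheta_\gamma=\Ad(\dot w)\sigma\gamma$ stabilises $\bH$. Consider the
groupoid with objects $\CU_\bH$ whose morphisms are the components of
transporters in $\bH$. Let $\CT_b$ be the set of isomorphism classes of its
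$\vartheta_\gamma$-points; this is independent of $\gamma\in\Omega$. There is
a map
$$\CT_b\to\CT,\qquad(u,h)\mapsto((\bM,su),h\dot w),$$
and the images of these maps partition $\CT$. Since $\cc$ fixes $\dot w$, the
map is compatible with \eqref{eq:ennola} for $\bH$ and for $\bG$. So for each
$\tau\in\Sigma$, specialisation identifies $\CT_b$ with the set of unipotent
classes of $\bH^F$, and the map with $u\mapsto(\bM,su)$.

\begin{proposition}\label{prop:green}
If $\Omega$ is small enough, there are for each $b$ a set $\CP_b$ of pairs of
$\bH$, and polynomials $Q_{\iota,y}$ over $\Qbar$ for $\iota\in\CP_b$ and
$y\in\CT_b$, with the following property. For every $\tau\in\Sigma$, of either
sign, $\CP_b$ is the set of $F$-stable pairs, and
$$\CX_\iota(y)=\beta_{\iota,\tau}\,Q_{\iota,y}(t)\qquad(y\in\CT_b),$$
where $\beta_{\iota,\tau}$ is a non-zero value of $\CY_\iota$, and hence a
unit of $\Lambda$.
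\end{proposition}
\begin{proof}
Let $\CP_b$ be the set of pairs stable under $\vartheta_{\gamma_0}$. By (d)
and Theorem \ref{thm:stalks}, it is also the set of pairs stable under
$\vartheta_\gamma$, or under $\cc\vartheta_\gamma$, for any $\gamma\in\Omega$.

Let $A$ be the complex of $\iota\in\CP_b$. Choose an isomorphism
$\vartheta_{\gamma_0}^*A\to A$. Composing it with the descent datum of $A$
over $E_0$, we get isomorphisms $\phi_\gamma:\vartheta_\gamma^*A\to A$ for all
$\gamma\in\Omega$. For $y=(u,h)$ put
$$f_\gamma(y)=\sum_k(-1)^k\Tr\bigl(\mathcal H^k_uA\xrightarrow{\,h\inv\,}
\mathcal H^k_{\vartheta_\gamma u}A\xrightarrow{\,\phi_\gamma\,}
\mathcal H^k_uA\bigr).$$
The action of $\Gal(\Qbar/E_0)$ on the stalks is continuous, so $f_\gamma(y)$
is a continuous function of $\gamma$ with values in $\Qbar_2$.

If $t>0$, then by (d) the function $\CX_\iota$ at $\tau$ is a non-zero
multiple of $f_{\gamma_\tau}$. If $t<0$, it is a non-zero multiple of the
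analogous trace, formed for $\gamma=\gamma_\tau$ with $\cc\vartheta_\gamma$,
the isomorphism $\phi_\gamma\circ\vartheta_\gamma^*(\phi_\cc)$ and the point
$(u,hj_{\vartheta_\gamma u})$. This inserts between the two arrows above the
map $\phi_\cc\circ j_{\vartheta_\gamma u}\inv$, which is the identity by
Theorem \ref{thm:stalks}. So $\CX_\iota$ is proportional to $f_{\gamma_\tau}$
in this case also.

Choose $y'\in\CT_b$ lying in $C_\iota$ with $f_{\gamma_0}(y')\ne0$, and shrink
$\Omega$ so that $f_\gamma(y')\neq0$ throughout. By Lemma \ref{lem:polys},
$f_{\gamma_\tau}(y)/f_{\gamma_\tau}(y')=R_\tau(t)$ for a unique
$R_\tau\in\mathcal R$. Suppose that $\gamma_{\tau_k}\to\gamma_0$ and that
$R_{\tau_k}=R$ for all $k$. Then $t_k\to t_0$ in $\BZ_2$, so
$R(t_0)=R_{\tau_0}(t_0)$ and hence $R=R_{\tau_0}$. As $\mathcal R$ is finite,
$R_\tau$ is therefore constant on $\Sigma$ once $\Omega$ is small enough. Take
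this polynomial as $Q_{\iota,y}$, and put $\beta_{\iota,\tau}=\CY_\iota(y')$.
\end{proof}

We fix such an $\Omega$.

\section{Generic functions and Brauer's characterisation of characters}
\label{s:generic}

\begin{definition}\label{def:generic}
A {\em generic function} is a map $X$ from the disjoint union of the sets
$\CT_b$ to $\Qbar[v]$ of the form
$$X(y)=\sum_{\iota\in\CP_b}n_{b,\iota}\,v^{2c_\iota}Q_{\iota,y}(v^2)
\qquad(y\in\CT_b),$$
with constants $n_{b,\iota}\in\Qbar$, called its {\em coefficients}.
\end{definition}

Let $\tau\in\Sigma$ and $\chi\in\Irr G(t)$. By Proposition \ref{prop:green},
the functions $y\mapsto v_\tau^{2c_\iota}Q_{\iota,y}(t)$ are multiples of the
$\wt\CX_\iota$ by units of $\Lambda$. There is thus a unique generic function
$X_\chi$ such that
\begin{equation}\label{eq:Xchi}
X_\chi(y)(v_\tau)=\sR^\bG_\bM\chi(su)
\quad\text{whenever $y$ specialises to $(\bM,su)$.}
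\end{equation}
For $\tau=\tau_0$ and $\bM=\bG$ these are the polynomials of the Introduction.
Let $\Sigma^+$ be the set of $\tau\in\Sigma$ for which $t$ is a positive
prime, large enough that $m_a^+(t)\ge\frac12\mu_at^{-d_a}$ for all $a\in\CT$.

\begin{proposition}\label{prop:finite}
As $\tau$ runs over $\Sigma^+$ and $\chi$ over $\Irr_\Pi G(t)$, only finitely
many generic functions $X_\chi$ occur. Their coefficients lie in $\Lambda$.
\end{proposition}
\begin{proof}
Fix $b=(\bM,s)$. The coefficients $n_{b,\iota}$ differ from the coefficients
$n_\iota$ of $(\sR^\bG_\bM\chi)_s$ in the basis $\wt\CX_\iota$ by the factors
$\beta_{\iota,\tau}$. The function $h\mapsto\sR^\bG_\bM\chi(sh)$ on $\bH^F$ is
integral, because $s$ is central in $\bH$. So Lemma \ref{lem:denom} shows that
the $n_{b,\iota}$ lie in $\Lambda$ and have bounded denominators.

The Galois conjugates of a value $\sR^\bG_\bM\chi(x)$ have the form
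$\sR^\bG_\bM\chi(x^k)$, so its degree is at most $|\CT|$ when $x$ is a
$\Pi$-element. The $n_{b,\iota}$ lie in the field generated by these values,
by $v_\tau$ and by the coefficients of the $Q_{\iota,y}$. Their degrees are
therefore bounded.

We now bound their absolute values, using \eqref{eq:coeff}. The group
$\bM_1=C_\bG(Z^\circ(\bL_w))$ is a Levi subgroup contained in $\bM$, with
$C^\circ_{\bM_1}(s)=\bL_w$ and $Z^\circ(\bM_1)=Z^\circ(\bL_w)$. By
\eqref{eq:charformula} and transitivity,
$$\sR^\bH_{\bL_w}\bigl((\sR^\bG_\bM\chi)_s\bigr)=(\sR^\bG_{\bM_1}\chi)_s.$$
Let $u\in\bL_w^F$ lie in the class $C_{\iota_0}$, and put $a=(\bM_1,su)$, so
that $d_a=2c_{\iota_0}$. By Lemma \ref{lem:types}(ii), $\chi$ takes the value
$\sR^\bG_{\bM_1}\chi(su)$ at each element of type $a$. Since
$\scal\chi\chi=1$, this value is $O(q^{c_{\iota_0}})$. We also have
$\wt\CX_{\iota_0,w}(u)=O(q^{c_{\iota_0}})$ and
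$|Z^\circ(\bL_w)^F|/|C_{\bL_w}(u)^F|=O(q^{-2c_{\iota_0}})$. Hence
\eqref{eq:coeff} gives $n_\iota=O(1)$. The same estimates apply after any
automorphism of $\Qbar$, because a Galois conjugate of $\chi$ is again
irreducible.

The $n_{b,\iota}$ thus have bounded denominators, bounded degrees and bounded
conjugates, and there are only finitely many such algebraic numbers.
\end{proof}

For $\tau\in\Sigma^+$ put $B_\tau=\{X_\chi\mid\chi\in\Irr_\Pi G(t)\}$. There
are finitely many such sets. For each of them, say $B$, let $Y_B$ be the set
of limits of convergent sequences $\gamma_{\tau_k}$ with $\tau_k\in\Sigma^+$,
$B_{\tau_k}=B$ and $t_k\to\infty$. The sets $Y_B$ are closed, and they cover
$\Omega$ by Chebotarev's theorem. Let $Z_B$ be the closure of the interior of
$Y_B$. Then
\begin{equation}\label{eq:cover}
\Omega=\bigcup_BZ_B,
\end{equation}
since the complement of the union is open and is covered by the boundaries of
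the $Y_B$, which are finitely many nowhere dense sets.

Suppose that $Y_B$ is non-empty and let $X\in B$. If $y$ and $y'$ have the
same image in $\CT$, the polynomials $X(y)$ and $X(y')$ agree at infinitely
many points. So we may regard $X$ as a function on $\CT$. For any function
$X:\CT\to\Qbar[v]$ and any $\tau\in\Sigma$, define a class function on $G(t)$
by
$$X_{[\tau]}(g)=X(\type g)(v_\tau).$$
If $B_\tau=B$, then by Lemma \ref{lem:types}(ii) the functions $X_{[\tau]}$,
for $X\in B$, are the distinct members of $\Irr_\Pi G(t)$. We fix a Galois
number field $E_1$ over which all the polynomials $X(a)$, for $X\in B$, are
defined. Note that $v_\tau\notin E_1$ when $|t|$ is a large prime.

\begin{theorem}\label{thm:integral}
Let $\tau\in\Sigma$ be a datum of either sign with $\gamma_\tau\in Y_B$. Then
$X_{[\tau]}$ is integral for every $X\in B$.
\end{theorem}
\begin{proof}
Put $f=X_{[\tau]}$, let $\chi\in\Irr G(t)$, and let $\lambda$ be a prime of
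$\Zbar$, of residue characteristic $\ell$. We show that $\scal f\chi$ is
integral at $\lambda$.

Suppose first that $\ell=p$. We have
$$\scal f\chi=\sum_s\frac{\scal{f_s}{\chi_s}}
{|C_\bG(s)^F:C^\circ_\bG(s)^F|},$$
summed over the semisimple classes of $G(t)$, and the denominators divide
$|W|$. The coefficients of $\chi_s$ in the basis $\wt\CX_\iota$ lie in
$\Lambda$, by Lemma \ref{lem:denom}. So do those of $f_s$: if $b$ is the type
of $s$, they are the coefficients $n_{b,\iota}$ of $X$ multiplied by units of
$\Lambda$. Finally, the numbers \eqref{eq:gram} have denominators prime to
$p$. Since $p>p_0$, the assertion follows.

Now let $\ell\ne p$. By Brauer's induction theorem
\cite[\S10, Theorem 18]{Se}, some multiple of $\chi$ by an integer prime to
$\ell$ is an integer combination of characters induced from subgroups
$\langle x\rangle\times P$, where $x$ has order prime to $\ell$ and $P$ is an
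$\ell$-group. It therefore suffices to show, for all such $x$ and $P$ and all
$\psi\in\Irr P$, that the polynomial
$$R(v)=\frac1{|P|}\sum_{y\in P}X(\type xy)(v)\,\psi(y\inv)$$
takes a $\lambda$-integral value at $v_\tau$.

Choose $\tau_k\in\Sigma^+$ with $B_{\tau_k}=B$,
$\gamma_{\tau_k}\to\gamma_\tau$ and $t_k\to\infty$. Apply Lemma
\ref{lem:subgroups} to $x_u$ and $S=\langle x_s\rangle P$. For large $k$ it
gives an element $x_k\in G(t_k)$, and a homomorphism $y\mapsto y_k$ from $P$
to its centraliser, such that $x_ky_k$ and $xy$ have the same type in $\CT$
for all $y\in P$. Thus
$$R(v_{\tau_k})=\frac1{|P|}\sum_{y\in P}X_{[\tau_k]}(x_ky_k)\psi(y\inv).$$
Since $X_{[\tau_k]}$ is a character, this is the trace of $x_k$ on the
multiplicity space of $\psi$, and so is an algebraic integer. For large $k$
the number $R(-v_{\tau_k})$ is a Galois conjugate of it, because $\sqrt{t_k}$
does not lie in the field of coefficients of $R$. Now $t_k\to t$ in
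$\BZ_\ell$, so for a suitable choice of signs $\pm v_{\tau_k}$ converges
$\lambda$-adically to $v_\tau$. Hence $R(v_\tau)$ is a $\lambda$-adic limit of
algebraic integers.
\end{proof}

\section{Character values and Ennola duality}\label{s:values}

\subsection{Irreducibility}

\begin{proposition}\label{prop:irr}
Let $\tau\in\Sigma$ be a datum of either sign with $\gamma_\tau\in Z_B$. Then
the functions $X_{[\tau]}$, for $X\in B$, are up to sign distinct irreducible
characters of $G(t)$.
\end{proposition}
\begin{proof}
Let $X,Y:\CT\to\Qbar[v]$. By Lemma \ref{lem:mass} there are rational functions
$\scal XY^+$ and $\scal XY^-$ of $\sqrt q$ which give
$\scal{X_{[\tau']}}{Y_{[\tau']}}$ for all $\tau'\in\Sigma$ of the
corresponding sign. Suppose that $\scal XX^+=\scal YY^+=1$. The terms
$m_a^+(q)|X(a)(\sqrt q)|^2$ are then bounded, so $X(a)$ has degree at most
$d_a$, and the same holds for $Y(a)$. Let $x_a$ and $y_a$ be their
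coefficients of $v^{d_a}$. As $|v_{\tau'}|^2=q$ for both signs,
\begin{equation}\label{eq:limit}
\lim_{q\to\infty}\scal XY^-=\sum_a\mu_ax_a\ol{y_a}
=\lim_{q\to\infty}\scal XY^+.
\end{equation}

Let $X\in B$. By a {\em conjugate} of $X$ we mean one of the finitely many
functions $X'$ obtained by applying an element of $\Gal(E_1/\BQ)$ to the
polynomials $X(a)$, and possibly replacing $v$ by $-v$. For any
$\tau'\in\Sigma$, each Galois conjugate of $X_{[\tau']}$ is of the form
$X'_{[\tau']}$. If $|t'|$ is a large prime, then conversely each
$X'_{[\tau']}$ is a Galois conjugate of $X_{[\tau']}$. Taking $\tau'$ with
$B_{\tau'}=B$, we find that $\scal{X'}{X'}^+=1$ for every conjugate, and that
$\scal XY^+=0$ for $Y\ne X$ in $B$. Moreover the polynomial $X(\bG,1)$ takes
integer values at the square roots of infinitely many primes, so it lies in
$\BQ[v^2]$. Thus $X_{[\tau']}(1)$ is always rational.

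We use the following remark. Let $f$ be a non-zero integral class function
such that $f(1)\in\BQ$ and $\scal{f'}{f'}<2$ for each Galois conjugate $f'$ of
$f$. Then $\pm f$ is an irreducible character. Indeed, the mean of
$|\alpha|^2$ over the conjugates $\alpha$ of a non-zero algebraic integer is
at least $1$, by the inequality of the means. So $f=\alpha\chi$ for a single
$\chi$, and $\alpha=f(1)/\chi(1)$ is an integer with $\alpha^2<2$.

Since $Z_B$ is non-empty, $Y_B$ has non-empty interior. So there are data
$\tau'$ with the same sign as $\tau$, with $\gamma_{\tau'}\in Y_B$, and with
$|t'|$ an arbitrarily large prime. By Theorem \ref{thm:integral},
\eqref{eq:limit} and the remark, $\pm X_{[\tau']}$ is irreducible when $|t'|$
is large. For these data $\scal{X'_{[\tau']}}{X'_{[\tau']}}=1$ for each
conjugate $X'$. Also $\scal{X_{[\tau']}}{Y_{[\tau']}}$ is an integer which
tends to $0$, for $Y\ne X$ in $B$. The corresponding rational functions are
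therefore identically $1$ and $0$. Evaluate them at $\tau$, and apply Theorem
\ref{thm:integral} and the remark once more.
\end{proof}

\begin{proposition}\label{prop:res}
In the situation of Proposition \ref{prop:irr}, we have
$\sR^\bG_\bM X_{[\tau]}(x)=X(\bM,x)(v_\tau)$ for all $(\bM,x)\in\CT$, and the
characters $\pm X_{[\tau]}$ are exactly the members of $\Irr_\Pi G(t)$.
\end{proposition}
\begin{proof}
Write the elements of $Z=Z^\circ(\bM)^F$ as $z=z_1z_2$, with $z_1$ of
$\Pi$-order and $z_2$ of $\Pi'$-order. By \S\ref{ss:reduction} and
\S\ref{ss:nbhd}, the group of the $z_1$ and the map
$z_1\mapsto(\bM,xz_1)\in\CT$ are the same for all data in $\Sigma$. Put
$$f_1(z)=\sR^\bG_\bM X_{[\tau]}(xz),\qquad f_2(z)=X(\bM,xz_1)(v_\tau).$$
By Lemma \ref{lem:uncert}(i), $f_1$ involves at most $|W|$ linear characters
of $Z$. The Fourier coefficients of $z_1\mapsto X(\bM,xz_1)$ are polynomials.
By the same lemma and \eqref{eq:Xchi}, at most $|W|$ of them are non-zero at
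$v_{\tau'}$ whenever $B_{\tau'}=B$. So at most $|W|$ of them are non-zero
polynomials, and $f_2$ also involves at most $|W|$ characters.

Suppose that $C^\circ_\bG(x_sz)\subset\bM$, and let $\bM'=C_\bG(z_2)$. Then
$f_1(z)=X_{[\tau]}(xz)=X(\bM',xz_1)(v_\tau)$. We have
$C^\circ_{\bM'}(x_sz_1)=C^\circ_\bG(x_sz)\subset\bM$. By
\eqref{eq:charformula} and \eqref{eq:Xchi}, the polynomials $X(\bM',xz_1)$ and
$X(\bM,xz_1)$ therefore agree at $v_{\tau'}$ whenever $B_{\tau'}=B$, and so
they are equal. Thus $f_1(z)=f_2(z)$, and Lemma \ref{lem:uncert}(ii) gives
$f_1=f_2$.

Taking $z=1$ proves the formula. Taking for $\bM$ the maximal tori, we see
that each $\sR^\bG_\bM X_{[\tau]}$ involves only characters of $\Pi$-order, so
that $\pm X_{[\tau]}\in\Irr_\Pi G(t)$. By Lemma \ref{lem:types}(iii) the
cardinality of $\Irr_\Pi G(t)$ is constant on $\Sigma$, and hence is $|B|$.
\end{proof}

\subsection{The main theorem}
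At $\tau_0$ every element is a $\Pi$-element and every irreducible character
lies in $\Irr_\Pi$. For $\tau\in\Sigma$, the identifications with $\CT$ give a
bijection $(\bM,x)\mapsto(\bM_\tau,x_\tau)$ from the classes of all rational
marked Levi subgroups for $G(t_0)$ to the classes of those for $G(t)$ whose
marked element is a $\Pi$-element. For $\bM=\bG$ it is a bijection from the
classes of $G(t_0)$ to the classes of $\Pi$-elements of $G(t)$. It preserves
the eigenvalues of $x_s$, viewed as complex roots of unity, and the geometric
class of $x_u$.

\begin{theorem}\label{thm:main}
Let $\bG$ and $\sigma$ be as in \S\ref{ss:setup}, let $\tau_0$ be a datum, and
let $\Pi$ be as in \S\ref{ss:nbhd}. For $\chi\in\Irr G(t_0)$ the generic
function $X_\chi$ defined by \eqref{eq:Xchi} is a function on $\CT$, and there
is a finite Galois extension $E$ of $\BQ$ with the following property.

Let $\tau$ be any datum, of either sign, such that $p\notin\Pi$ and
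$\gamma_\tau$ agrees with $\gamma_0$ on $E$. Then there are a bijection
$\chi\mapsto\chi_\tau$ from $\Irr G(t_0)$ to $\Irr_\Pi G(t)$ and signs
$\varepsilon_\chi$ such that
$$\sR^\bG_{\bM_\tau}\chi_\tau(x_\tau)=\varepsilon_\chi\,X_\chi(\bM,x)(v_\tau)
\qquad\text{for all }(\bM,x).$$
The right side is also the value of $\chi_\tau$ at every element of $G(t)$ of
type $(\bM_\tau,x_\tau)$. In particular, for all $g\in G(t_0)$,
$$\chi(g)=X_\chi(\bG,g)(v_{\tau_0})\quad\text{and}\quad
\chi_\tau(g_\tau)=\varepsilon_\chi\,X_\chi(\bG,g)(v_\tau).$$
\end{theorem}
\begin{proof}
Suppose that $\gamma_0\in Z_B$. Apply Proposition \ref{prop:res} at $\tau_0$.
It shows that each $X\in B$ satisfies \eqref{eq:Xchi}, up to sign, for some
$\chi\in\Irr G(t_0)$, and that each $\chi$ arises exactly once. By the
uniqueness in \eqref{eq:Xchi}, the members of $B$ are the functions $X_\chi$,
for $\chi\in\Irr G(t_0)$, up to sign.

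The $Z_B$ are finitely many closed sets. So by \eqref{eq:cover}, the union of
those which contain $\gamma_0$ is a neighbourhood of $\gamma_0$. Choose $E$
such that this neighbourhood contains every $\gamma$ which agrees with
$\gamma_0$ on $E$. For $\tau$ as in the statement, $\gamma_\tau$ and
$\gamma_0$ then lie in a common $Z_B$. The theorem follows from Proposition
\ref{prop:res} at $\tau$ and Lemma \ref{lem:types}(ii).
\end{proof}

Let $((\bM,1),\dot w)$ represent a class of rational Levi subgroups. The
theorem applies to the group $\bM$ with the automorphism $\Ad(\dot w)\sigma$
and the same set $\Pi$. It gives characters $\eta_\tau$ of $\bM_\tau^F$ and
signs $\varepsilon_\eta$, for $\eta\in\Irr(\bM^F)$.

\begin{corollary}\label{cor:induction}
If $E$ is large enough, then for all $\bM$, $\eta$ and $\chi$
$$\scal{R^\bG_{\bM_\tau}\eta_\tau}{\chi_\tau}
=\varepsilon_\eta\varepsilon_\chi\,\scal{R^\bG_\bM\eta}\chi.$$
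In particular $\chi_\tau$ is unipotent if and only if $\chi$ is.
\end{corollary}
\begin{proof}
Write $\sR^\bG_\bM\chi=\sum m_\eta\eta$. For $s\in\bM^F$ semisimple, the
functions $u\mapsto X_\chi(\bM,su)$ and
$u\mapsto\sum m_\eta X_\eta(\bM,su)$ both have the form of Definition
\ref{def:generic}. They agree at $v_{\tau_0}$, so they are equal. Therefore
$\varepsilon_\chi\sR^\bG_{\bM_\tau}\chi_\tau$ and
$\sum m_\eta\varepsilon_\eta\eta_\tau$ agree on the $\Pi$-elements of
$\bM_\tau^F$. Both lie in the span of $\Irr_\Pi(\bM_\tau^F)$, so they are
equal by the proof of Lemma \ref{lem:types}(iii). For the last statement, take
for $\bM$ the maximal tori and for $\eta$ the trivial character.
\end{proof}

\subsection{Unipotent characters at unipotent elements, and concluding remarks}
When character values are already known to be polynomial on a residue class,
the field $E$ disappears from the statement. We spell this out for the part of
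the table considered in \cite{DLM2}.

\begin{corollary}\label{cor:unip}
Let $a$ and $d$ be coprime integers, and let $Y(v)$ be a matrix over
$\Qbar[v]$. Suppose that for each large prime $r\equiv a\pmod d$ the matrix
$Y(\sqrt r)$ is, in some ordering, the table of values of the unipotent
characters of $G(r)$ at the unipotent classes. Let $q\equiv-a\pmod d$ be a
power of a prime $p>p_0$. Then $Y(i\sqrt q)$ is the corresponding table of
$G(-q)$, up to the signs of the rows.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:main} and Corollary \ref{cor:induction} with $t_0=-q$,
enlarging $E$ so that it contains the $d$-th roots of unity. Let $X(v)$ be the
matrix of the $X_\chi(\bG,u)$, for unipotent $\chi$ and $u$. For infinitely
many primes $r\equiv a\pmod d$, the matrices $X(\sqrt r)$ and $Y(\sqrt r)$
agree up to orderings and the signs of the rows. One choice of orderings and
signs occurs infinitely often, and so holds identically in $v$.
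\end{proof}

The duality has content even when $G(-q)\simeq G(q)$. For example, if
$q\equiv1\pmod4$ then $\SL_2(q)$ has a principal series character for which
$X_\chi$ takes the value $(v^2+1)/2$ at the identity and the values
$(1\pm v)/2$ at the regular unipotent classes. At $t=-r$, where
$r\equiv3\pmod 4$, we obtain the negative of a cuspidal character of
$\SL_2(r)$, of degree $(r-1)/2$ and with values $(-1\mp\sqrt{-r})/2$.

We close by noting what the method does not give. The bound $p_0$ comes from
spreading out and is not made explicit, so for $\GL_n$ Kawanaka's theorem
remains stronger, since it allows every $p$. The field $E$ depends on
$\tau_0$, and we have not shown that it may be taken to be abelian. Finally,
the theorem compares the character tables of two families of groups without
computing either of them.

\appendix

\section{Rotation of the nilpotent cone}\label{s:nahm}

Let $\bH$ be a connected complex reductive group, and $\cc$ the conjugation
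defining a compact real form $K$, with Lie algebra $\fk$. Let $\CN$ be the
nilpotent cone of $\fk\otimes\BC$. Triples are defined as in
\S\ref{ss:marked}.

\begin{theorem}\label{thm:rotation}
There is a continuous map $[0,\pi]\times\CN\to\CN$, written
$(\theta,e)\mapsto r_\theta(e)$, such that $r_0$ is the identity,
$r_\pi=\cc$, each $r_\theta$ preserves each nilpotent orbit, and
$r_\theta(e)=\Ad(\exp\theta\rho_2)e$ whenever $e=\rho_2+i\rho_3$ for a triple
$\rho$.
\end{theorem}

We may suppose that $\fk$ is semisimple, and we give it an invariant inner
product. Nahm's equations for a map $T:[0,\infty)\to\fk^3$ are
\begin{equation}\label{eq:nahm}
\frac{dT_1}{ds}=-[T_2,T_3],\qquad\frac{dT_2}{ds}=-[T_3,T_1],\qquad
\frac{dT_3}{ds}=-[T_1,T_2].
\end{equation}
For a triple $\rho$, let $\CW_\rho\subset\fk^3$ be the set of initial values
$T(0)$ of the solutions for which $sT(s)$ converges, as $s\to\infty$, to a
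$K$-conjugate of $\rho$. Kronheimer's theorem is the following statement.

\begin{quote}
{\em The map $T\mapsto T_2+iT_3$ is a bijection from $\CW_\rho$ onto the
nilpotent orbit of $\rho_2+i\rho_3$.}
\end{quote}
This is the case of \cite[Theorem 1]{Kr} in which one of the two limiting
homomorphisms is zero. In that paper the equations are written, up to
normalisation, for $sT(s)$ as a function of $\log s$. What remains is to show
that these bijections fit together continuously.

\begin{proof}[Proof of Theorem \ref{thm:rotation}]
Let $\CW$ be the union of the $\CW_\rho$. The $K$-classes of triples
correspond bijectively to the nilpotent orbits, so $T\mapsto T_2+iT_3$ is a
continuous bijection $\CW\to\CN$. The set $\CW$ is stable under positive
scalars and under the forward flow of \eqref{eq:nahm}. The action of $\SO(3)$
on $\fk^3=\fk\otimes\mathbb R^3$ preserves \eqref{eq:nahm} and takes each
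triple to a $K$-conjugate of itself, so it preserves each $\CW_\rho$.

We show that $\CW$ is closed. Put $\Phi(T)=\scal{T_1}{[T_2,T_3]}$. Along any
solution,
$$\frac d{ds}|T|^2=-6\Phi(T),\qquad
\frac d{ds}\Phi(T)=-\sum_{j<k}\bigl|[T_j,T_k]\bigr|^2.$$
A solution starting in $\CW$ tends to $0$. Hence $\Phi\ge0$ along it, and
$|T(s)|\le|T(0)|$. By continuity, the flow exists for all $s\ge0$ on the
closure $\ol\CW$ and preserves it, and on $\ol\CW$ we have $\Phi\geq0$ and
$T_2+iT_3\in\CN$.

Suppose that $T\in\ol\CW$ and $\Phi(T)=0$. The derivative of $\Phi$ must then
vanish at $T$, so the $T_j$ commute. Thus $T_2+iT_3$ is both semisimple and
nilpotent, and $T_2=T_3=0$. By rotational symmetry $T_1=0$ also. Since
$\ol\CW$ is a closed cone, it follows that $\Phi(T)\ge a|T|^3$ on $\ol\CW$ for
some $a>0$. The first equation above then gives $s|T(s)|\le1/(3a)$ for each
solution in $\ol\CW$. As a function of $\log s$, the map $A=sT(s)$ is a
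gradient trajectory of the polynomial $\frac12|A|^2-\Phi(A)$. Being bounded,
it converges to a critical point by {\L}ojasiewicz's theorem \cite{Lo}. The
critical points are the triples, so $T(0)\in\CW$. Hence $\CW$ is closed.

The map $\CW\to\CN$ is homogeneous, is defined on a closed cone, and vanishes
only at $0$. It is therefore proper, and so is a homeomorphism. Let $r_\theta$
correspond under it to the rotation
$$T\longmapsto(T_1\cos\theta-T_3\sin\theta,\ T_2,\
T_3\cos\theta+T_1\sin\theta).$$
Then $r_\theta$ preserves each orbit, and
$r_\pi(T_2+iT_3)=T_2-iT_3$. A triple $\rho$ lies in $\CW$, since $\rho/(s+1)$
is a solution. The rotation takes it to $\Ad(\exp\theta\rho_2)\rho$, which
gives the last assertion.
\end{proof}

\end{document}
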